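# Extended states for the Vladimirov Laplacian with a random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak V$ be the Vladimirov Laplacian on $\mathbb Q_p^n$, the sum of the $p$-adic fractional derivatives of orders $\alpha_1,\dots,\alpha_n$. We add an i.i.d. Cauchy potential, constant on unit balls, with values in the real symmetric $N\times N$ matrices. We prove that absolutely continuous spectrum occurs for some $N$ if and only if $\sum_i(1+2\alpha_i)^{-1}>1$. For Vladimirov's choice $\alpha_i=2$ this means $n\ge6$. In high dimension we also obtain absolutely continuous spectrum for scalar potentials, and hence an Anderson transition for the $p$-adic Schrödinger operator. The proof follows the Faber–Krahn inequality of a Dirichlet form attached to a scattering matrix, while the channels of that matrix are closed in random order.

## 1. Introduction

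Schrödinger operators on ultra-metric spaces have been studied for more than thirty years, both in $p$-adic Quantum Mechanics and as hierarchical models of disordered media. The known results point to localization. In this paper we show that extended states exist as well, and we find the dimension in which they appear.

Let $X=(\mathbb Q_p/\mathbb Z_p)^n$ be the group of unit balls of $\mathbb Q_p^n$. On one factor, let $\mathrm Q_k$ be the operator of averaging over balls of radius $p^k$. The fractional derivative acts on functions that are constant on unit balls by
$$\mathfrak D^\alpha=\sum_{k\ge0}p^{-\alpha k}(\mathrm Q_k-\mathrm Q_{k+1}).\tag{1.1}$$
Its jump kernel at distance $r$ is
$$J_\alpha(r)=\frac{p^\alpha-1}{1-p^{-1-\alpha}}\,r^{-1-\alpha}.$$
The *Vladimirov Laplacian* [16], [17] is $\mathfrak V=\sum_{i=1}^n\mathfrak D^{\alpha_i}_{x_i}$, where $\alpha_i>0$. We consider
$$H=\mathfrak V+\lambda V\quad\text{in }\ell^2(X;\mathbb C^N),\qquad\lambda>0.\tag{1.2}$$
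Here the $V_x$ are independent real symmetric $N\times N$ matrices with density proportional to $\det(1+V^2)^{-(N+1)/2}$. For $N=1$ this is the Cauchy potential of Lloyd [11]. For general $N$ it is an orbital model in the sense of Wegner [18].

Bendikov, Grigor'yan, Pittet and Woess [4] identified $\mathfrak D^\alpha$ as an isotropic Laplacian. They deduced that $\mathfrak V$ has a complete system of compactly supported eigenfunctions, and that it is transient if and only if $\sum1/\alpha_i>1$. For $n=N=1$ the operator (1.2) is the hierarchical Anderson model. Its spectrum is pure point by Molchanov [12]; see also Kritchevski [9] and von Soosten and Warzel [14]. With a single factor, no potential at all produces absolutely continuous spectrum [15]. Further results on that case are in Bendikov, Grigor'yan and Molchanov [3].

Outside the ultra-metric setting, absolutely continuous spectrum was obtained by Klein [8] on trees. A recent preprint of OpenAI [13] obtains it for the nearest neighbour Laplacian on $\mathbb Z^d$, $d\ge3$; see also Yang and Yin [19]. In both cases the free operator already has such spectrum. Here the free operator is non-local and has pure point spectrum, so the extended states have to be created by the potential.

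The decisive quantity is
$$A_*=\sum_{i=1}^n\frac1{1+2\alpha_i}.$$
By the criterion of [4], $A_*>1$ means that the process with the *squared* jump kernel of $\mathfrak V$ is transient. We prove the following almost sure statements (Theorems 4.1 and 4.4).

- If $A_*\le1$, then $H$ has no absolutely continuous spectrum, for any $N$ and $\lambda$.
- If $A_*>1$, then for every $\lambda$ and every compact interval avoiding finitely many energies, the spectrum fills that interval and is purely absolutely continuous there, provided $N$ is large enough.
- If $N=1$, all $\alpha_i$ are equal and $n$ is large, then for a suitable $\lambda$ there is an interval of purely absolutely continuous spectrum.

The Cauchy law is used in an essential way. We do not decide whether $N=1$ suffices in the whole range $A_*>1$.

In Section 2 we place an absorber at each site and consider the resulting unitary scattering matrix. Its squared entries define a Dirichlet form. Replacing one absorber by the random potential transforms this form, on average, into its trace on the remaining absorbers. The spectral type is determined by whether a positive conductance survives when all absorbers are gone.

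Section 3 contains the main argument. The fluctuations of the form are controlled by a matrix martingale, as in the randomized Gaussian elimination of Kyng and Sachdeva [10]. A Laplacian of squared resolvent entries and power sums of its rows are also basic in [13], where exceptional regions are repaired locally using decay of the resolvent. We use no result of [13], and we treat exceptional regions by two other observations. First, the sum of the $1.01$-th powers of the conductances decreases in mean under the removal of *any* absorber (Lemma 3.6). Second, the logarithm of each conductance is a submartingale, so the long jumps of $\mathfrak V$ keep renewing the Faber–Krahn inequality on very large scales (Lemmas 3.2 and 3.9).

In Section 4 we deduce the results stated above.

## 2. The scattering matrix and its Dirichlet form

A *box* is a product of balls centred at $0$, and thus a finite subgroup of $X$. For a symmetric kernel $k\ge0$, a weight $w\ge0$ and a real function $f$ we write
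$$\mathcal E_k(f)=\frac12\sum_{a,b}k_{ab}(f_a-f_b)^2,\qquad w[f]=\sum_aw_af_a^2,\qquad|w|=\sum_aw_a,\qquad\|f\|_F^2=\sum_{a\in F}f_a^2 .$$
Sums of entries are denoted by $k(a,F)$ and $k(F,F')$. Quadratic forms are identified with their matrices.

### 2.1. Closing a channel

Fix an energy $E\in\mathbb R$. The operator
$$Z=1+2i\lambda(\mathfrak V-E-i\lambda)^{-1}$$
is unitary and has a symmetric matrix. The Cayley transform $C_x=(V_x-i)(V_x+i)^{-1}$ is distributed according to the circular orthogonal ensemble [6]. We may therefore write $C_x=U_x\omega_xU_x^T$, where $U_x$ is a Haar unitary and $\omega_x$ is diagonal with uniform phases, all independent.

A *channel* is a pair $a\in X\times\{1,\dots,N\}$. It carries a phase $\omega_a$. Initially all channels are *open*, and the *scattering matrix* is the symmetric unitary matrix $S=U^*Z\overline U$. For any such matrix put
$$c_{ab}=|S_{ab}|^2,\qquad\pi_a=1-c_{aa},\qquad\mathcal E=\mathcal E_c .$$

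To *close* a channel $u$ means to delete it and to pass to
$$S'_{ab}=S_{ab}+\frac{S_{au}S_{ub}}{\omega_u-S_{uu}}=S_{ab}+\zeta\varphi_a\varphi_b,\qquad a,b\ne u,\tag{2.1}$$
where $\varphi_a=S_{au}/\sqrt{\pi_u}$ and $\zeta=\pi_u/(\omega_u-S_{uu})$. Then $\nu_a=|\varphi_a|^2$ is a probability vector. (If $\pi_u=0$, put $\varphi=0$.) Averaging over $\omega_u$ gives
$$\mathbb E\zeta=0,\qquad\mathbb E|\zeta|^2=\pi_u,\qquad|\zeta|\le2.$$
Closing a finite set $Y$, with complement $O$, produces $S_{OO}+S_{OY}(\omega_Y-S_{YY})^{-1}S_{YO}$, whatever the order.

**Lemma 2.1.** *The matrix $S'$ is symmetric and unitary. For finitely supported $f$,*
$$\mathcal E'(f)=\mathcal E(f)-\pi_u\big(f_u-\nu(f)\big)^2+W(f),\qquad\mathbb EW=0,\qquad|W(f)|\le12\operatorname{Var}_\nu f,\tag{2.2}$$
*where $\nu(f)=\sum\nu_af_a$. Moreover, $\mathbb Ec'_{ab}=c_{ab}+\pi_u\nu_a\nu_b$ and $\mathbb E\log c'_{ab}\ge\log c_{ab}$.*

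**Proof.** Orthogonality of rows gives $\sum_{b\ne u}\overline{S_{ab}}\varphi_b=-S_{uu}\overline{\varphi_a}$. Hence
$$S'S'^*=1+\big(|\zeta|^2-\pi_u-2\operatorname{Re}\zeta S_{uu}\big)\varphi\varphi^*=1 .$$
Expanding $|S'_{ab}|^2$, we obtain (2.2) with
$$W=\operatorname{Re}(\zeta B)+(|\zeta|^2-\pi_u)\operatorname{Var}_\nu,\qquad B(f)=\sum_{a,b\neq u}\overline{S_{ab}}\varphi_a\varphi_b(f_a-f_b)^2 .$$
With $g=f-\nu(f)$ we have
$$B(f)=-2S_{uu}\,\nu[g]-2\sum_{a,b\neq u}\overline{S_{ab}}\,g_a\varphi_a\,g_b\varphi_b,$$
so $|B|\le4\operatorname{Var}_\nu$. The last inequality is Jensen's, since (2.1) is holomorphic in $\overline{\omega_u}$ and equals $S_{ab}$ at the origin. ∎

Suppose that each channel to be closed is chosen without looking at the unused phases. Then $S_{ab}$ is a martingale, $\log c_{ab}$ is a submartingale, and $\mathcal E(f)$ is a supermartingale for each fixed $f$. An entry is regarded as frozen once one of its channels is closed.

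### 2.2. Transmission and spectral type

Given a box $B$, close all channels over $B\setminus\{0\}$. Let $S^B$ be the remaining $N\times N$ block at the site $0$, and let $\mathbf 1_0$ be the indicator of the channels at that site. Set
$$\mathcal T_B(E)=\mathbb E\big(N-\|S^B\|_{HS}^2\big)=\mathbb E\,\mathcal E(\mathbf 1_{0}),\qquad\mathcal T(E)=\inf_B\mathcal T_B(E).$$
The proof of purity below follows Jakšić and Last [7].

**Lemma 2.2.** *(a) If $\mathcal T=0$ almost everywhere, then almost surely $H$ has no absolutely continuous spectrum.*

*(b) If $\mathcal T>0$ on an interval $I$, then almost surely $I\subset\operatorname{spec}H$ and the spectrum in $I$ is purely absolutely continuous.*

**Proof.** Let $\mathsf G=(H-z)^{-1}$. For finite $B$ we have $\mathsf G_{BB}=(\lambda V_B-\Sigma_B)^{-1}$, where the matrix Herglotz function $\Sigma_B$ does not depend on $V_B$.

Define $Z(z)$ with $z$ in place of $E$, and put $Y=B\setminus\{0\}$. The resolvent identity gives
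$$Z_{00}+Z_{0Y}(C_Y-Z_{YY})^{-1}Z_{Y0}=1+2i\lambda\,\mathsf G^Y(0,0),$$
where $\mathsf G^Y$ is the resolvent with $V_x$ replaced by $-i$ outside $Y$. For $\operatorname{Im}z>0$ these contractions form a martingale in $B$. Indeed, $\|Z(z)\|<1$, and every term of the Neumann series that contains $C_x^{-1}$ has mean zero in $C_x$. By strong resolvent convergence the limit is $(\Sigma_0-i\lambda)(\Sigma_0+i\lambda)^{-1}$.

For almost every $E$, the representation of the martingale as conditional expectations of its limit passes to $z=E+i0$. The limit is unitary exactly when $\operatorname{Im}\Sigma_0=0$. So, for almost every $E$,
$$\mathcal T(E)>0\iff\mathbb P\big(\operatorname{Im}\mathsf G(0,0;E+i0)\ne0\big)>0 .$$
This proves (a).

For (b), we first note that almost surely no entry $\mathsf G_{ab}(z)$ vanishes identically. Take a box $B$ containing both sites. Then $\mathsf G_{ab}(i\eta)$ is rational in $V_B$, and $\Sigma_B(i\eta)=i\eta-\mathfrak V_{BB}+O(1/\eta)$. At the complex point $\lambda V_x=i\eta+t-\mathbf 1\mathbf 1^T$, the matrix to be inverted is within $O(1/\eta)$ of a fixed irreducible matrix with non-positive off-diagonal entries. For large $t$ the inverse of the latter has positive entries. So for large $\eta$ the rational function is non-zero, and it is non-zero at almost every real point. Consequently, for almost every $E$, all $\mathsf G_{ab}(E+i0)$ are almost surely non-zero.

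Fix such an $E\in I$ and a channel $a$. By ergodicity, $\operatorname{Im}\Sigma_B\neq0$ for some box $B$ containing the site of $a$. We have
$$\operatorname{Im}\mathsf G_{aa}=\|(\operatorname{Im}\Sigma_B)^{1/2}\mathsf G_{BB}\delta_a\|^2 .$$
Suppose that $\langle\xi,\mathsf G_{BB}\delta_a\rangle$ vanishes identically in $V_B$. Differentiation in the diagonal entry $V_{bb}$ gives $\langle\xi,\mathsf G_{BB}\delta_b\rangle\mathsf G_{ba}\equiv0$ for each $b$, whence $\xi=0$. Therefore $\operatorname{Im}\mathsf G_{aa}(E+i0)>0$ almost surely.

Thus the spectral measure of $\delta_a$ has positive density almost everywhere in $I$. Its singular part in $I$ is carried by the null set on which $\lambda V_{aa}-1/\mathsf G_{aa}$ has no boundary value in the open upper half-plane. This set does not depend on $V_{aa}$, whose conditional law has a density. By spectral averaging the set almost surely carries no mass. ∎

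### 2.3. The free scattering matrix

Let $\varrho_i$ be the spectral measure of $\sum_{l\ne i}\mathfrak D^{\alpha_l}_{x_l}$ at $\delta_0$, and put
$$h_i(E)=-2i\lambda\int(t-E-i\lambda)^{-2}\,d\varrho_i(t).$$

**Lemma 2.3.** *For every subgroup $B\subset X$,*
$$\sum_{y\notin B}|Z(0,y)|^2\le4\lambda^{-2}\sum_{y\notin B}\mathfrak V(0,y)^2.\tag{2.3}$$
*If $x,y$ differ only in the $i$-th coordinate, at distance $r$, then*
$$|Z(x,y)+h_i(E)J_{\alpha_i}(r)|\le4\lambda^{-2}(p/r)^{\alpha_i}J_{\alpha_i}(r).\tag{2.4}$$

**Proof.** The operator $Z$ is a function of $\mathfrak V$ with Lipschitz constant $2/\lambda$. By Plancherel's theorem, for each character $\chi$,
$$\sum_y|Z(0,y)|^2|1-\chi(y)|^2\le4\lambda^{-2}\sum_y\mathfrak V(0,y)^2|1-\chi(y)|^2 .$$
Averaging over the annihilator of $B$ yields (2.3).

Let $h(s)=1+2i\lambda\int(s+t-E-i\lambda)^{-1}d\varrho_i(t)$ and $r=p^m$. By (1.1),
$$Z(x,y)=\sum_{k\ge m}p^{-k}\big(h(p^{-\alpha_ik})-h(p^{-\alpha_i(k-1)})\big).$$
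Since $h'(0)=h_i(E)$ and $|h''|\le4\lambda^{-2}$, we obtain (2.4). ∎

Note that the sum of $J_\alpha^2$ outside a ball of radius $r\geq1$ is at most $Cr^{-1-2\alpha}$.

### 2.4. Faber–Krahn inequalities

The first lemma is the usual truncation argument, cf. [5].

**Lemma 2.4.** *Let $\mathcal F=\mathcal E_k+w$ on a finite set, and let $m(v)=a+bv^{1/d}$ with $a,b\geq0$ and $d>1$. If $\|f\|^2\le m(|\operatorname{supp}f|)\mathcal F(f)$ for all $f$, then $\|f\|_F^2\le C_d\,m(|F|)\mathcal F(f)$ for all $f$ and $F$.*

**Proof.** Assume $f\ge0$ and put $v=|F|$. Let $t_l$ be the $(2^lv)$-th largest value of $f$, or $0$ if there is none. The hypothesis applied to $(f\wedge t_l-t_{l+1})_+$ gives
$$2^lv(t_l-t_{l+1})^2\le m(2^{l+1}v)\mathcal F(f).$$
Summing the square roots, we get $vt_0^2\le Cm(v)\mathcal F(f)$. It remains to apply the hypothesis to $(f-t_0)_+$. ∎

Fix $n'\le n$ and $R\ge1$. Let $L_i$ be the largest power of $p$ with $L_i^{1+2\alpha_i}\le R$. Let $\Pi_i$ be the operator of averaging over the $NL_i$ channels whose sites differ only in the $i$-th coordinate, by at most $L_i$.

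**Lemma 2.5.** *Let $k_i\le\Pi_i$, $i\le n'$, be symmetric kernels on a set $G$ with row sums at least $\delta$. If $f$ is supported in $F\subset G$ and $|F|<(\delta/2)^{n'}L_1\cdots L_{n'}$, then*
$$\|f\|^2\le(C/\delta)^{n'}\sum_i\mathcal E_{k_i}(f).$$

**Proof.** Put $F_0=F$ and $F_i=\{a\in F_{i-1}:\Pi_i(a,F_{i-1})\ge\delta/2\}$. By induction, $\Pi_i\cdots\Pi_1\mathbf 1_F\ge(\delta/2)^i$ on $F_i$. The entries of $\Pi_{n'}\cdots\Pi_1$ are at most $1/(L_1\cdots L_{n'})$, so $F_{n'}=\emptyset$.

For $a\in F_{i-1}\setminus F_i$ we have $k_i(a,G\setminus F_{i-1})\ge\delta/2$. Hence
$$\tfrac\delta2\|f\|^2_{F_{i-1}\setminus F_i}\le2\mathcal E_{k_i}(f)+2\|f\|^2_{F\setminus F_{i-1}},$$
and we iterate in $i$. ∎

## 3. The closing process

Throughout this section we fix $n'\le n$ and $d$ with
$$1<d<A':=\sum_{i\le n'}(1+2\alpha_i)^{-1}.$$
Constants depend only on $p,d,\alpha_1,\dots,\alpha_{n'}$. In particular, they do not depend on $n$ or $N$. The integer $j$ is assumed to be large, and $o(1)$ refers to $j\to\infty$.

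### 3.1. A criterion for positive transmission

Put $\kappa=\frac12(1-1/d)$, $\beta=\frac1{100}$, $q=1+\beta$ and
$$\sigma_j=e^{-j^{10}},\qquad\rho_j=\sigma_j^{\kappa/10^6},\qquad\varepsilon_j=e^{-j^{21/2}},\qquad m_j(v)=j^{12}+\sigma_j^\kappa v^{1/d}.$$
The exact exponents are unimportant. We use that $\varepsilon_j$ is smaller than any power of $\sigma_j$, whereas the ratios $\sigma_j/\sigma_{j+1}$ and $\varepsilon_j/\varepsilon_{j+1}$ are $\rho_j^{-o(1)}$.

Only channels over a large box $\Lambda$ will be closed. Let $M$ be their number, and let $\Omega$ be the set of those currently open. Functions on $\Omega$ are extended by zero. For $a,b\in\Omega$ put
$$z_{ab}=c_{ab}\quad(a\ne b),\qquad z_{aa}=\big(|S_{aa}|-\tfrac1{10}\big)_+^2,$$
$$\Phi_a=\sum_bz_{ab}^q,\qquad\Psi_a=\sum_b\psi_j(z_{ab}),\qquad\psi_j(z)=z^q\min\{1,z\rho_j^{-400}\}^{j^{3/4}}.$$
Let $\Phi=\sum\Phi_a$ and $\Psi=\sum\Psi_a$. Since $z$ has row sums at most $1$,
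$$\Psi_a\le\Phi_a\le\Psi_a+\rho_j^4.\tag{3.1}$$

Given a starting index $j_0$, set $t_j=j^{10}-j_0^{10}$ and $s_j=e^{-t_j}\ge\sigma_j$. We say that a random state satisfies $(H_j)$ if there is a random weight $e\ge0$ on $\Omega$ such that
$$\|f\|_F^2\le m_j(|F|)\big(\mathcal E(f)+e[f]\big)\quad\text{for all }f\text{ and }F\subset\Omega,\tag{3.2}$$
$$\mathbb E|e|\le\varepsilon_jM,\qquad\mathbb E\Phi\le\rho_j^{550}s_jM,\qquad\mathbb E\Psi\le\rho_j^{3/2}\varepsilon_jM.\tag{3.3}$$
The weight $e$ is a fictitious killing term which compensates for the exceptional regions.

**Theorem 3.1.** *Let $j_0$ be large enough and $\Theta=\sigma_{j_0}^{-2}$. Assume the following.*

*(i) $\lambda\ge1/\Theta$, and $|Z(x,y)|^2\ge\Theta^{-1}r^{-2-2\alpha_i}$ whenever $x,y$ differ only in a coordinate $i\le n'$, at distance $r\ge\Theta$.*

*(ii) Initially $\mathbb Ec_{aa}\le10^{-4}$, and $(H_{j_0})$ holds for all large boxes $\Lambda$.*

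*Then $\mathcal T(E)>0$.*

The proof takes the rest of this section. Choose $\chi>0$ with $d(1+\chi)^3<A'$. An *epoch* is the set of $j\ge j_0$ with $(1+\chi)^{l+2}\le j^{21/2}<(1+\chi)^{l+3}$, for some integer $l$. With an epoch we associate the first index $j_+$ after it, and the numbers
$$R=\exp\big((1+\chi)^l\big),\qquad\delta=\sigma_{j_+}^2=R^{-o(1)}.$$
We run the process up to a time $t_{j_1}$ at which an epoch ends. The box $\Lambda$ is taken so large that its sides exceed all the $L_i$ that occur, and that initially $\mathcal E(\mathbf 1_\Omega)\le\varepsilon_{j_1}M$. By Lemma 2.1 the last bound persists in mean.

*Stage $j$* is the time interval $[t_j,t_{j+1}]$. At its beginning we select a *core* $G_j\subset\Omega$, defined below. Each channel has a *basic* exponential clock of rate $1$ and is closed when it rings. During stage $j$, a channel $a$ is closed at the additional rate $j^2-1$ as long as
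$$a\notin G_j,\quad\text{or}\quad\Phi_a>\rho_j^{500},\quad\text{or}\quad|S_{aa}|>\tfrac1{10}.\tag{3.4}$$
Let $\Omega_t$ be the set of open channels at time $t$. Let $\Omega^\natural_t\supset\Omega_t$ be the set of channels whose basic clock has not rung.

In §§3.2–3.5 we show that $(H_j)$ at time $t_j$ implies $(H_{j+1})$ at time $t_{j+1}$. There we omit the index $j$, shift the stage to $[0,T]$ with $T=t_{j+1}-t_j\asymp j^9$, and write $K=j^2$. The symbols $\Omega,\mathcal E,\pi,c$ without a time index refer to the start of the stage, except in §3.4. We denote by $c^\circ$ the off-diagonal part of $c$ on $\Omega$.

A random quantity is *negligible* if its mean is at most $M\exp(-\rho^{-1/11})$. We also use repeatedly that
$$0\le w\le h,\quad|w|\le hv\quad\Longrightarrow\quad w[f]\le h\max_{|F|\le\lceil v\rceil}\|f\|_F^2.\tag{3.5}$$

### 3.2. The core

Put $\delta_0=j^{-11}$. We use three kinds of symmetric substochastic kernels on $\Omega$.

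1. The kernel $k=(c^\circ)^2$.
2. The kernels $k^{(v)}=\vartheta_v(\vartheta_v+\mathcal E+e)^{-1}$, where $\vartheta_v=\delta_0/(2m(v))$ and $v$ runs over the powers of $2$ with $m(v)\le\sigma^2/\varepsilon$. There are $O(j^{21/2})$ of them.
3. For $i\le n'$, the restriction $k_i$ of $\Pi_i$ to the far pairs with $c_{ab}\ge R^{-1-\chi}\Pi_i(a,b)$. A pair with $\Pi_i(a,b)>0$ is called *far* if its sites are at distance greater than $\delta L_i$.

They satisfy
$$\mathcal E_k\le2\mathcal E,\qquad\vartheta_v\mathcal E_{k^{(v)}}\le\mathcal E,\qquad R^{-1-\chi}\mathcal E_{k_i}\le\mathcal E.\tag{3.6}$$
For the first bound, estimate the variance around each intermediate point $u$ by the mean square deviation from $f_u$. For the second, note that $k^{(v)}\le\vartheta_v(\vartheta_v+\mathcal E)^{-1}$ entrywise, and that $1-\vartheta_v(\vartheta_v+\mathcal E)^{-1}\le\mathcal E/\vartheta_v$ as forms.

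First delete from $\Omega$ the set $D_0$ of channels with $\Phi_a>\rho^{500}$ or, if $j>j_0$, with $a\notin G_{j-1}$. Then delete, one at a time, any channel whose row sum over the remaining set is less than $\delta_0$ for a kernel of kind 1 or 2, or less than $\delta$ for a kernel of kind 3. What is left is the core $G=G_j$.

On the core the killing term can be made much smaller.

**Lemma 3.2.** *For all $F\subset G$ and all $f$ on $\Omega$,*
$$\|f\|_F^2\le j^{34}m(|F|)\big(\mathcal E(f)+\rho\varepsilon\|f\|^2\big).$$

**Proof.** Restrict the kernels to $G$ and put
$$\mathcal F=\sum_v\vartheta_v\mathcal E_{k^{(v)}}+R^{-1-\chi}\sum_i\mathcal E_{k_i}+\rho\varepsilon .$$
By (3.6), $\mathcal F(f|_G)\le j^{11}(\mathcal E(f)+\rho\varepsilon\|f\|^2)$. In view of Lemma 2.4, it suffices to show that $\|f\|^2\le4j^{22}m(v)\mathcal F(f)$ when $f$ is supported in $F\subset G$, $|F|\le v$, and $v$ is a power of $2$.

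If $m(v)\le\sigma^2/\varepsilon$, then (3.2) gives $\|\mathbf 1_Fk^{(v)}\mathbf 1_F\|\le\vartheta_vm(v)=\delta_0/2$. Hence $\mathcal E_{k^{(v)}}(f)\ge\frac12\delta_0\|f\|^2$, as required.

If $m(v)\ge1/(\rho\varepsilon)$, the last term of $\mathcal F$ suffices.

In the remaining case $v\le\varepsilon^{-d-o(1)}\le R^{d(1+\chi)^3+o(1)}$, while $(\delta/2)^{n'}L_1\cdots L_{n'}=R^{A'-o(1)}$. Lemma 2.5 gives $\mathcal F(f)\ge R^{-1-\chi-o(1)}\|f\|^2$. This is enough, because $m(v)>\sigma^2/\varepsilon\ge R^{(1+\chi)^2-o(1)}$. ∎

We record one more property of $k$. If $\Phi_a\le\rho$, then $k_{ab}\le\rho^{1/2}$ for all $b$. Given the start of the stage, each channel of $\Omega$ belongs to $\Omega_t^\natural$ independently with probability $e^{-t}=\rho^{o(1)}$. By Chernoff's inequality, for fixed $t\le T$,
$$\#\{a:\Phi_a\le\rho,\ k(a,\Omega_t^\natural)>2e^{-t}\}\ \text{ is negligible}.\tag{3.7}$$

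### 3.3. Fluctuations of the Dirichlet form

Call the closing of $u$ *rough* if $\Phi_u>\rho$ at that moment, and *smooth* otherwise. Let $W_t$ be the sum of the forms $W$ from (2.2) over the smooth closings up to time $t$. Let $b_t$ be the sum of the weights $12\nu|_\Omega$ over the rough ones.

Given $f$ on $\Omega_t$, extend it to a function $\Gamma f$ on $\Omega$ by going backwards in time and setting $f_u=\nu(f)$ at each closing. The matrix $\Gamma$ is substochastic. Summing (2.2) gives
$$\mathcal E_t(g|_{\Omega_t})\le(\mathcal E+W_t+b_t)(g),\qquad\mathcal E_t(f)\ge(\mathcal E+W_t-b_t)(\Gamma f).\tag{3.8}$$
Put $\mathcal A_t=\mathcal E+e+b_t$, $Y_t=\mathcal A_t^{-1/2}W_t\mathcal A_t^{-1/2}$ and $\mu=\rho^{1/10}$. Let $r_t$ be the number of eigenvalues of $Y_t$ outside $[-\mu,\mu]$.

**Lemma 3.3.** *We have $\mathbb Er_t\le4M\exp(-\frac12\rho^{-1/10})$.*

**Proof.** At a smooth closing, $\pi_u\ge\frac12$ and $\nu\le\rho^{1/2}$ on $\Omega$. By (3.2) and (3.5), $\operatorname{Var}_\nu\le\ell\mathcal A_t$ with $\ell=2j^{12}\rho^{1/2}$. By (2.2), the jump $\Delta$ of $Y_t$ has mean zero and satisfies
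$$\|\Delta\|\le12\ell,\qquad\Delta^2\le144\,\ell\,\mathcal A_t^{-1/2}\operatorname{Var}_\nu\mathcal A_t^{-1/2}.$$
Next, $\pi_u\operatorname{Var}_\nu f\le\sum_ac_{ua}(f_a-f_u)^2$ for the current conductances, and the sum of these terms over $u$ is at most $2\mathcal E_t(f)$. By (3.8), the sum of $\mathbb E\Delta^2$ over smooth $u$, weighted by the rates, is at most $a(1+Y_t)$. Here $a=576K\ell=\rho^{1/2-o(1)}$.

We use the exponential method of Ahlswede and Winter [1], with the decreasing parameter $x(t)=(\rho^{1/5}+at)^{-1}$. Note that $x\|\Delta\|\le1$. By the Golden–Thompson inequality, the smooth closings and the change of $x$ give $\operatorname{Tr}\cosh(xY_t)$ a drift of at most
$$ax^2\operatorname{Tr}\big[(1+Y_t)\cosh(xY_t)-Y_t\sinh(xY_t)\big]\le2ax^2\operatorname{Tr}\cosh(xY_t).$$
Here we used $ye^{-xy}\le1$. A rough closing increases $\mathcal A_t$ and leaves $W_t$ unchanged, so it can only decrease the singular values of $Y_t$.

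Since $aT\rho^{-2/5}\to0$, we get $\mathbb E\operatorname{Tr}\cosh(xY_t)\le2M$ and $x\ge\frac12\rho^{-1/5}$. The claim follows by Markov's inequality. ∎

Put $v_*=\varepsilon^{-2d}$. Then $v_*r_t$ is negligible.

**Lemma 3.4.** *For each weight $w\ge0$ on $\Omega$ there is a weight $\tilde w\ge0$ on $\Omega_t$ with*
$$|\tilde w|\le|w|+\mu|e|+2|b_t|+2v_*r_t$$
*such that, whenever $|\operatorname{supp}f|\le v_*$,*
$$\mathcal E_t(f)+\tilde w[f]\ge(1-\mu)\min\{\mathcal E(g)+w[g]:\ g=f\text{ on }\Omega_t\}.\tag{3.9}$$
*Moreover,*
$$\sum_{a\in\Omega_t}(\pi_a(t)-\pi_a-\mu)_+\le\mu|e|+2|b_t|+2r_t .$$

**Proof.** Let $w'=w+\mu e+2b_t$. Consider the form $\mathcal E_t(f)+w'[\Gamma f]$ minus the right side of (3.9). By (3.8) it is non-negative on a subspace of codimension at most $r_t$. Taking for $g$ the extension by zero shows that it is at least $-2\|f\|^2$ everywhere. So it is bounded below by $-B$, where $B\ge0$ and $\operatorname{Tr}B\le2r_t$.

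Now $B(f)\le v_*\sum B_{aa}f_a^2$ for the functions in question, and $w'[\Gamma f]\le(\Gamma^Tw')[f]$ by Jensen's inequality. Take $\tilde w=\Gamma^Tw'+v_*\operatorname{diag}B$.

Similarly, on functions extended by zero, the form $\mathcal E_t-(1+\mu)\mathcal E-\mu e-2b_t$ has at most $r_t$ positive eigenvalues, each at most $2$. Its diagonal entries give the last assertion. ∎

**Lemma 3.5.** *For $j^2\le t\le T$ there is a weight $h_t\geq0$ with $\mathbb E|h_t|\le3\varepsilon M+4\mathbb E|b_t|$ such that*
$$\langle f,c_t^\circ f\rangle\le e^{-3j}\|f\|^2+h_t[f]$$
*for all $f\ge0$ on $\Omega_t$ with $|\operatorname{supp}f|\le\sigma^{-\kappa/2}$.*

**Proof.** Let $D$ be the set of $a$ with $\Phi_a(0)>\rho$ or $k(a,\Omega^\natural_{j^2})>2e^{-j^2}$. By (3.1), (3.3) and (3.7), $\mathbb E|D|\le3\rho^{1/2}\varepsilon M$.

Suppose first that $F=\operatorname{supp}f$ avoids $D$. Then $\|\mathbf 1_Fc^\circ\|^2=\|\mathbf 1_Fk\mathbf 1_F\|\le2e^{-j^2}$. Let $g$ be any function on $\Omega$ that equals $f$ on $F$. Split $|g|$ into its $v=\lfloor\sigma^{-\kappa}\rfloor$ largest values and the rest. By (3.2), the first part has squared norm at most $2j^{12}\mathcal A_0(g)$. The square of the second part is therefore pointwise at most $2j^{12}\mathcal A_0(g)/v$. Hence
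$$\big\|c^\circ|g|\big\|_F\le e^{-j^2/3}\mathcal A_0(g)^{1/2}.$$
Since $\mathcal E(g)\ge\pi[f]-2\langle f,c^\circ|g|\rangle$, it follows that
$$\mathcal A_0(g)\ge\pi[f]-2e^{-j^2/3}\|f\|^2 .$$
Lemma 3.4 with $w=e$ now gives
$$\langle f,c_t^\circ f\rangle=\pi(t)[f]-\mathcal E_t(f)\le2(\mu+e^{-j^2/3})\|f\|^2+\big(\tilde e+(\pi(t)-\pi-\mu)_+\big)[f].$$
For general $f$, the part on $D$ adds at most $2\|f\|\|f\|_D\le e^{-4j}\|f\|^2+e^{4j}\|f\|_D^2$. So we may take $h_t=\tilde e+(\pi(t)-\pi-\mu)_++e^{4j}\mathbf 1_D$. ∎

### 3.4. The size of the entries

In this subsection $c,z,\pi,\Phi,\Psi$ refer to the current time. Put $\bar q=q+j^{3/4}$. The function $\psi(z)/z^q$ is non-decreasing, and $\psi(z)/z^{\bar q}$ is non-increasing.

**Lemma 3.6.** *Close a channel $u$ and average over its phase.*

*(a) In every state, $\mathbb E\Phi'\le\Phi-\frac12\Phi_u$.*

*(b) If $\Phi_u>\rho^3$, then $\mathbb E\Psi'\le\Psi-\frac14\Psi_u$.*

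*(c) If $\Phi_u\le\rho^3$, then*
$$\mathbb E\Psi'\le\Psi-(2-\rho)\Psi_u+\psi(z_{uu})+C\bar q^2\sum_{a,b\ne u}c_{ua}c_{ub}\frac{\psi(z_{ab})}{z_{ab}}.$$
*The same holds with $\Phi$ and $z^q$ in place of $\Psi$ and $\psi$.*

**Proof.** Each $z_{ab}$ is the squared distance from $S_{ab}$ to a point or a disc. So, for $s>1$, the Hessian of $z_{ab}^s$ as a function of $S_{ab}$ lies between $0$ and $2s(2s-1)z_{ab}^{s-1}$.

(a) By Taylor's formula and (2.1),
$$\mathbb Ez_{ab}'^{\,q}-z_{ab}^q\le q(2q-1)10^\beta\,\pi_u\nu_a\nu_b\,y_{ab}^\beta,\qquad y_{ab}=\tfrac12(z_{ab}+\nu_a\nu_b).$$
The kernel $y$ is symmetric and substochastic. The number $\nu_a\nu_by_{ab}^\beta$ is the geometric mean of
$$\nu_a^qy_{ab},\qquad\nu_b^qy_{ab},\qquad\nu_a^q\nu_b,\qquad\nu_b^q\nu_a$$
with weights $\frac\beta2,\frac\beta2,\frac{1-\beta}2,\frac{1-\beta}2$. Hence $\sum\nu_a\nu_by_{ab}^\beta\le\sum\nu_a^q$, and the remaining entries gain at most $1.06\,\pi_u\sum\nu_a^q$ in total.

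The deleted row and column carry $2\sum_{a\ne u}c_{ua}^q+z_{uu}^q$. If $\pi_u\ge\frac1{100}$, the gain is at most $1.12\sum_{a\neq u}c_{ua}^q$. Otherwise the gain is at most $0.011$, while $z_{uu}^q\ge0.7$. In both cases (a) follows.

(b) By the Hessian bound, $z_{ab}^q-\psi(z_{ab})+2\bar q^2\rho^4|S_{ab}|^2$ is a convex function of $S_{ab}$. Together with (a) and (3.1), this gives
$$\mathbb E\Psi'-\Psi\le-\tfrac12\Phi_u+(2\bar q^2+2)\rho^4 .$$

(c) Here $\nu_a\le2c_{ua}$. Suppose that $\nu_a\nu_b<z_{ab}/\bar q^2$. Bound $\psi$ from above by that one of its two power branches which is active at $z_{ab}$. Taylor's formula bounds the gain by $C\bar q^2\nu_a\nu_b\psi(z_{ab})/z_{ab}$.

Otherwise
$$\psi(z'_{ab})\le(\bar q+2)^{2\bar q}\psi(\nu_a\nu_b)\le(C\bar q)^{2\bar q}c_{ua}^q\psi(c_{ub}).$$
These terms add up to at most $(C\bar q)^{2\bar q}\Phi_u\Psi_u\le\rho\Psi_u$. ∎

**Lemma 3.7.** *At the end of the stage, $\Phi$ and $\Psi$ satisfy (3.3) with the index $j+1$. Moreover, $\mathbb E|b_T|\le\rho^{1/3}\varepsilon M$, and $\mathbb E\Phi\le\rho^{549}s_jM$ throughout the stage.*

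**Proof.** Let $\mathcal X$ be the last sum in Lemma 3.6(c), summed over all $u$ with $\Phi_u\le\rho^3$. A channel of rate $1$ has $z_{uu}=0$ and $\Psi_u\le\rho^{95j^{3/4}}\le\varepsilon^2$. So the drifts of $\Psi$ and $\Phi$ are at most
$$-\tfrac K4\Psi+K\varepsilon^2M+CK\bar q^2\mathcal X\qquad\text{and}\qquad-(2-\rho)\Phi+CK\bar q^2\mathcal X,$$
respectively. In the second expression $\mathcal X$ is formed with $z^q$. The following estimates of $\mathcal X$ apply to both functions.

Since $y\psi(z)/z\le\psi(y)+\psi(z)$, we have $\mathcal X\le2\Psi$. Thus, up to time $j^2$, both means grow by a factor of at most $e^{j^6}$.

Now let $t\ge j^2$, $\eta=j^{-500}$ and $z_0=\rho^{60000}$. The terms of $\mathcal X$ with $z_{ab}\le z_0$ contribute at most $|\Omega_t|\psi(z_0)/z_0$. Those with $z_{ab}\le\eta c_{ub}$ or $c_{ub}\le\eta z_{ab}$ contribute at most $2\eta^\beta\Psi$. Each remaining term is at most $\eta^{-\bar q}c_{ua}\xi^b_u\xi^b_a$, where
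$$\xi_a^b=\psi(z_{ab})^{1/2}\,\mathbf 1\{z_{ab}>\eta z_0\}.$$
Note that $\eta^{-\bar q}\le e^j$, and that $\xi^b$ is supported on at most $1/(\eta z_0)\le\sigma^{-\kappa/2}$ channels.

We have $\sum_b\xi_u^b\xi_a^b\le(\rho^3\Psi_a)^{1/2}$. So the channels $a$ with $\Psi_a>\rho^2$ contribute at most $\rho^{1/2}\Psi$ to $\sum c_{ua}\xi_u^b\xi_a^b$. For the others, apply Lemma 3.5 to each $\xi^b$ restricted to $\{\Psi_a\le\rho^2\}$ and sum over $b$. This gives at most $e^{-3j}\Psi+\rho^2|h_t|$. Since $K\bar q^2\eta^\beta\to0$, we obtain
$$CK\bar q^2\mathcal X\le\tfrac1{10}\Psi+e^{2j}\big(\rho^2|h_t|+|\Omega_t|\psi(z_0)/z_0\big).\tag{3.10}$$

Put $y(t)=\mathbb E\Psi(t)/M$ and $y_*=\sup_{[0,T]}y$. Counting the rough closings by means of (3.1) gives $\mathbb E|b_T|\le24KT\rho^{-1}y_*M$. Also $\psi(z_0)/z_0\le\varepsilon^2$. Hence, for $t\ge j^2$,
$$y'\le-\tfrac K8y+e^{3j}(\rho^2\varepsilon+\rho y_*).$$
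It follows first that $y_*\le\rho^{3/2-o(1)}\varepsilon$, which yields the bound on $b_T$. It then follows that $y(T)\le\rho^{2-o(1)}\varepsilon$. Since
$$\psi_{j+1}\le e^{O(j^{39/4})}\psi_j=\rho^{-o(1)}\psi_j,$$
we obtain the claim for $\Psi$.

For $\Phi$ we have $z_0^\beta=\rho^{600}$ and $\mathbb E|\Omega_t|\le s_jM$. By (3.10), for $t\ge j^2$,
$$(\mathbb E\Phi)'\le-\tfrac32\mathbb E\Phi+e^{3j}\rho^{600}s_jM .$$
Both claims for $\Phi$ follow, because $\rho_{j+1}^{550}s_{j+1}\ge e^{-1.1T}\rho_j^{550}s_j$. ∎

### 3.5. The Faber–Krahn inequality at the next stage

**Lemma 3.8.** *At the end of stage $j$, condition $(H_{j+1})$ holds.*

**Proof.** It remains to construct the new weight. Let $\gamma=e^{-T}=\sigma_{j+1}/\sigma_j$ and
$$D=\{b\in G:k(b,\Omega_T^\natural)>2\gamma\}.$$
By (3.7), $|D|$ is negligible.

Take $F\subset G\cap\Omega_T$ and any $g$ on $\Omega$. Since $k(a,G)\ge\delta_0$ on $G$, (3.6) gives
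$$\delta_0\|g\|_F^2\le8\mathcal E(g)+2\sum_{b\in G}k(b,F)g_b^2.$$
Outside $D$ the weights $k(b,F)$ are at most $2\gamma$, and their sum is at most $|F|$. By (3.5) and Lemma 3.2, their contribution to the right side is at most
$$4\gamma j^{34}m(|F|/\gamma)\big(\mathcal E(g)+\rho\varepsilon\|g\|^2\big).$$
With $w=\rho\varepsilon+\mathbf 1_D$ we obtain
$$\|g\|_F^2\le m'(|F|)\big(\mathcal E(g)+w[g]\big),\qquad m'(v)=9j^{11}+4j^{45}\gamma^{2\kappa}\sigma^\kappa v^{1/d}.$$
The gain $\gamma^{2\kappa}=\gamma^{1-1/d}$ comes from $d>1$.

Put $e'=\tilde w+\mathbf 1_{\Omega_T\setminus G}+\rho\varepsilon$. Then, for all $f$ on $\Omega_T$,
$$\|f\|^2\le2m'(|\operatorname{supp}f|)\big(\mathcal E_T(f)+e'[f]\big).$$
For $|\operatorname{supp}f|\le v_*$ this follows from Lemma 3.4. For larger supports it follows from $\rho\varepsilon\,m'(v_*)\ge1$. As $2C_dm'\le m_{j+1}$, Lemma 2.4 yields (3.2).

A channel outside $G$ survives the stage with probability $e^{-KT}\le\varepsilon^2$. By Lemmas 3.3, 3.4 and 3.7,
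$$\mathbb E|e'|\le(\mu+3\rho^{1/3})\varepsilon_jM\le\varepsilon_{j+1}M.\qquad∎$$

### 3.6. Survival

The process is now defined up to time $t_{j_1}$, and we return to the original time variable. It remains to show that the additional closings (3.4) spare most channels. We use the following consequence of the memoryless property: a channel that is open at time $t\le t_l$ belongs to $\Omega^\natural_{t_l}$ with conditional probability $s_le^t$.

**Lemma 3.9.** *As $j_0\to\infty$, uniformly in $j_1$,*
$$\sum_js_j^{-1}\,\mathbb E|\Omega_{t_j}\setminus G_j|=o(M).$$

**Proof.** *Kernels of kind 3.* Fix an epoch and $i\le n'$. Write $s=s_{j_+}$ and $\Omega^\natural=\Omega^\natural_{t_{j_+}}$. Call a far pair *broken* if $c_{ab}<R^{-1-\chi}\Pi_i(a,b)$ at some time up to $t_{j_+}$. Stop $c_{ab}$ at the first such time, or else at $t_{j_+}$. Let $y_{ab}$ be the stopped value of $Rc_{ab}/\Pi_i(a,b)$.

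Divide $\Lambda$ into slabs according to the ball of radius $\delta L_i$ that contains the $i$-th coordinate. Let $\mathcal S$ be the sum of the energies of their indicators. It is a supermartingale. By (2.3) and the choice of $\Lambda$, initially $\mathcal S\le\delta^{-C}M/R$.

Far pairs join different slabs. By Lemma 2.1, the total drift of the stopped conductances is at most $2j_+^2\mathcal S$. Therefore, for some constant $C_1$,
$$\sum_{\text{far}}\Pi_i(a,b)\,\mathbb Ey_{ab}\le\delta^{-C_1}M .$$

Given the basic clocks, $\log c_{ab}$ is still a submartingale. Initially $c_{ab}$ equals $|Z(x,y)|^2$ times the squared modulus of an entry of a Haar unitary. The logarithm of the latter factor has mean at least $-\log N-C$. Since $\delta L_i\ge\Theta$, assumption (i) gives
$$\mathbb E[\log y_{ab};\ a,b\in\Omega^\natural]\ge-s^2(\log\Theta+C).$$
On the other hand, with $x=\delta^{-C_1-1}$,
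$$\log y_{ab}\le-\chi\log R\cdot\mathbf 1_{\text{broken}}+\log x+y_{ab}/x .$$
Let $\mathcal B$ be the $\Pi_i$-mass of the broken pairs in $\Omega^\natural$. Combining the last three displays with $\delta\le s^2$, we get
$$\mathbb E\mathcal B\le Cs^2M\,\frac{j_+^{10}}{\log R}\le Cs^2Mj_+^{-1/2}.$$

Let $D$ be the set of channels of $\Omega^\natural$ that are deleted from a core during the epoch because of $k_i$. The cores are nested. So each $a\in D$ has $\Pi_i$-mass less than $\delta$ on unbroken far pairs $(a,b)$ with $b\in D$ deleted later. It has mass at most $\delta$ on pairs that are not far. Since $\Pi_i$ is an averaging projection,
$$|D|^2/M\le\Pi_i(D,D)\le3\delta|D|+\mathcal B .$$
Hence $\mathbb E|D|\le CsMj_+^{-1/4}$.

By the memoryless property, $s^{-1}\mathbb E|D|$ is the contribution of these deletions to the sum in the lemma. The numbers $j_+$ grow geometrically, so the total over all epochs is $O(Mj_0^{-1/4})$.

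*Kernels of kinds 1 and 2.* Fix a stage and let $D=\Omega\setminus G$. Let $D_{\mathsf k}$ be the part deleted because of one such kernel $\mathsf k$. The deletion rule gives
$$\mathsf k(D_{\mathsf k},G)\le\delta_0|D_{\mathsf k}|,\qquad\mathsf k(D_{\mathsf k},D_{\mathsf k})\le2\delta_0|D_{\mathsf k}|.$$
As $\mathsf k$ is non-negative definite,
$$\mathsf k(D_{\mathsf k},D)\le(2\delta_0|D_{\mathsf k}||D|)^{1/2}\le\tfrac18|D_{\mathsf k}|+4\delta_0|D|.$$
With $n_{\mathsf k}=\sum_{a\notin D_0}\big(\frac12-\mathsf k(a,\Omega)\big)_+$, this yields $|D_{\mathsf k}|\le4n_{\mathsf k}+16\delta_0|D|$. There are $o(1/\delta_0)$ kernels. Hence $|D|$ is at most twice the sum of $|D_0|$, of $4\sum n_{\mathsf k}$, and of the number of deletions of kind 3.

By (3.3) and the last lines of §3.5, $\mathbb E|D_0|\le2\rho^{50}s_jM$. Since $\pi_a\ge0.9$ outside $D_0$, the kernel of kind 1 has $n_{\mathsf k}\le|D_0|+2\mathcal E(\mathbf 1_\Omega)$. For a kernel of kind 2 we have $\mathbf 1-\mathsf k\mathbf 1=\vartheta_v^{-1}\mathsf k(\mathcal E\mathbf 1+e)$, so that
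$$\mathbb En_{\mathsf k}\le2\varepsilon M/\vartheta_v\le4j^{11}\sigma^2M .$$
After division by $s_jM$, all these bounds are summable in $j$. ∎

**Proof of Theorem 3.1.** Let $s=s_{j_1}$ and $\Omega^\natural=\Omega^\natural_{t_{j_1}}$. A channel $a\in\Omega^\natural$ is open at the end, with $\pi_a\ge0.99$, unless one of the following events occurs.

1. It is deleted from a core.
2. It undergoes an additional closing while $\Phi_a>\rho_j^{500}$.
3. At some time $|S_{aa}|>\frac1{10}$.

By Lemma 3.9, the first event concerns $o(sM)$ channels in mean. By Lemma 3.7, the second concerns at most $sM\sum_j\rho_j^{48}$.

For the third, closing $u$ increases $\sum_{a\ne u}c_{aa}$ in mean by $\pi_u\sum_{a\in\Omega}\nu_a^2\le2\Phi_u$. This bound is clear for $\pi_u\ge\frac12$, and otherwise $\Phi_u\ge\frac13$. Apply Doob's inequality to $S_{aa}$, conditionally on $a\in\Omega^\natural$, and use Lemma 3.7. The mean number of channels concerned is at most $100\,sM\big(10^{-4}+\sum_j\rho_j^{500}\big)$.

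Thus, for large $j_0$, on average at least $sM/2$ channels are open at the end with $\pi_a\ge0.99$.

Fix a box $B\subset\Lambda$. Call a channel $a$ at the site $x$ *isolated* if it is the only channel of $\Omega^\natural$ over $x+B$. On average, at most $N|B|s^2M$ channels of $\Omega^\natural$ are not isolated.

Condition on $U$ and on all clocks. While $a$ is open, $S_{aa}$ is the conditional expectation, given the phases used so far, of its value after closing all other channels over $\Lambda$. Stop just before $a$ is closed, or at the end. Then close whatever other channels remain over $x+B$. By Jensen's inequality, the resulting $\pi_a$ has mean at most that obtained by closing only the other channels over $x+B$. After averaging over $U$, the latter mean is at most $\mathcal T_B$.

If $a$ is isolated and open at the end, nothing remained to be closed. Summing over $a$, we obtain
$$sM\,\mathcal T_B\ge0.99\big(sM/2-N|B|s^2M\big).$$
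Letting $j_1\to\infty$ gives $\mathcal T_B\ge0.49$ for every $B$. ∎

## 4. Random Schrödinger operators in $\mathbb Q_p^n$

### 4.1. The critical dimension

**Theorem 4.1.** *Let $\lambda>0$.*

*(a) If $A_*\le1$, then for every $N\ge1$ the operator $H$ almost surely has no absolutely continuous spectrum.*

*(b) If $A_*>1$, there is a finite set of energies with the following property. For every compact interval $I$ that avoids this set, and every $N\ge N_0(p,\alpha,\lambda,I)$, almost surely $I\subset\operatorname{spec}H$ and the spectrum in $I$ is purely absolutely continuous.*

**Example 4.2.** Let all $\alpha_i=2$, so that $A_*=n/5$. The Markov process of $\mathfrak V$ is transient for $n\ge3$, but absolutely continuous spectrum appears only for $n\ge6$. In particular, it never appears for Vladimirov's operator on $\mathbb Q_p^3$.

**Proof of Theorem 4.1.** (a) Let $B_R$ be the box with sides $L_1,\dots,L_n$. By (2.3), initially $\mathcal E(\mathbf 1_{B_R})\le CR^{A_*-1}\le C$. For fixed $R$, the mixed energy $\mathcal E(\mathbf 1_{B_R},\mathbf 1_{B_{R'}})$ tends to $0$ as $R'\to\infty$.

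So we can choose $R_1<\dots<R_l$ such that the mean $f$ of the $l$ indicators has $\mathcal E(f)\le2C/l$. This function equals $1$ at the site $0$ and vanishes outside $B_{R_l}$. By the supermartingale property, $\mathcal T(E)\le2C/l$. Hence $\mathcal T\equiv0$, and Lemma 2.2(a) applies.

(b) Take $n'=n$ and $d\in(1,A_*)$. Each $h_i$ is real analytic and behaves like $-2i\lambda E^{-2}$ at infinity. So the $h_i$ have finitely many zeros, and these form the exceptional set. By (2.4), assumption (i) of Theorem 3.1 holds on $I$ for large $j_0$. Fix such a $j_0$ and put $\varepsilon=\varepsilon_{j_0}$. We verify (ii) for large $N$.

The blocks of $S$ are $Z(x,y)U_x^*\overline{U_y}$. The entries of $U_x^*\overline{U_y}$ have fourth moments $O(N^{-2})$. Hence
$$\mathbb Ec_{aa}\le C/N,\qquad\mathbb E\Psi\le\mathbb E\Phi\le CN^{-\beta}M .$$
Let $D=\{a:\Phi_a>N^{-\beta/2}\}$ and $e=\mathbf 1_D+\varepsilon/2$. Then $\mathbb E|e|\le\varepsilon M$ for large $N$.

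For $a\notin D$ we have $\pi_a\ge\frac12$ and $c^\circ_{ab}\le N^{-\beta/4}$. So, if $|\operatorname{supp}f|\le v_*=\varepsilon^{-2d}$,
$$\mathcal E(f)+e[f]\ge\big(\tfrac12-2v_*N^{-\beta/4}\big)\|f\|^2\ge\tfrac13\|f\|^2 .$$
For supports of size $v>v_*$ we have $\|f\|^2\le2\varepsilon v^{1/d}e[f]$. Lemma 2.4 now gives (3.2). The claim follows from Theorem 3.1 and Lemma 2.2(b). ∎

**Corollary 4.3.** *Consider $\mathfrak V+\lambda V$ in $L^2(\mathbb Q_p^n;\mathbb C^N)$, with $V$ constant on unit balls. It has absolutely continuous spectrum for some $N$ if and only if $A_*>1$.*

**Proof.** In each coordinate, the orthogonal complement of the functions constant on unit balls is spanned by eigenfunctions of $\mathfrak D^{\alpha_i}$ supported in single unit balls [4]. So the operator is a direct sum of $H$ and of shifts of operators of the form (1.2) in fewer coordinates. These have smaller $A_*$. ∎

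### 4.2. Scalar potentials

In high dimension the large number of coordinates takes over the role of $N$.

**Theorem 4.4.** *Let $N=1$, $\alpha_1=\dots=\alpha_n=\alpha$ and $a=\langle\delta_0,\mathfrak D^\alpha\delta_0\rangle$. There are $l,\eta>0$, depending only on $p$ and $\alpha$, such that the following holds for all large $n$ and $\lambda=l\sqrt n$. Almost surely, the interval $|E-na|\le\eta\sqrt n$ belongs to $\operatorname{spec}H$, and the spectrum there is purely absolutely continuous.*

**Proof.** Fix an integer $n'>1+2\alpha$ and $d\in(1,A')$. Put $j_0=\lceil(\log n)^{1/10}\rceil$. Then $\sigma_{j_0}=n^{-1-o(1)}$ and $n^2\le\Theta\le n^3$. We verify the assumptions of Theorem 3.1.

*Choice of $l$ and $\eta$.* The spectral measure of $\mathfrak V$ at $\delta_0$ is the law of a sum of $n$ bounded i.i.d. variables with mean $a$ and variance $b^2>0$. Let $\xi$ be a centred Gaussian variable of variance $b^2$. Choose $l$ so that $\mathbb E\,l^2/(\xi^2+l^2)=\frac12$. At $E=na$, the central limit theorem and Gaussian integration by parts give
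$$Z(0,0)\to1+2il\,\mathbb E(\xi-il)^{-1}=0,\qquad\lambda h_i\to-2il^2\,\mathbb E(\xi-il)^{-2}=il^2/b^2 .$$
Both quantities are equicontinuous in $(E-na)/\sqrt n$. So, for small $\eta$ and large $n$, we have $|Z(0,0)|\le10^{-2}$ and $|h_i|\ge c/\lambda$ on the whole interval. By (2.4), assumption (i) holds.

*Size of the entries.* Let $w(y)$ be the number of non-zero coordinates of $y$. Applying (2.3) to the subgroups $\{y_i=0\}$ gives
$$\sum_y|Z(0,y)|^2w(y)\le Cn\lambda^{-2}=:C_2.\tag{4.1}$$
The kernel $Z$ is invariant under permutations of coordinates. If $0<w(y)<n$, the orbit of $y$ has at least $n$ points. If $w(y)=n$, we use (4.1). In both cases $|Z(0,y)|^2\le C/n$. Thus $z_{ab}\le C/n$ for all $a,b$, which gives the bounds on $\Phi$ and $\Psi$ in (3.3).

*The Faber–Krahn inequality.* Take $e\equiv\varepsilon_{j_0}$ and let $v=|\operatorname{supp}f|$. The case $v>v_*$ is covered by $e$, as before.

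Let $n^{C_3}<v\le v_*$, where $C_3$ is a large constant. Apply Lemma 2.5 with $R=Cv^{1/A'}$ and $\delta=\frac12$, taking for $k_i$ the restriction of $\Pi_i$ to the pairs at distance $L_i$. By (i),
$$\|f\|^2\le C\Theta v^{1/A'}\mathcal E(f)\le\sigma_{j_0}v^{1/d}\mathcal E(f).$$

Finally, let $v\le n^{C_3}$ and $F=\operatorname{supp}f$. By (4.1), the jumps with $w>4C_2$ have total mass at most $\frac14$. Let $\hat c$ be the rest of the off-diagonal kernel.

A sum of $2m$ jumps of $\hat c$ can vanish only if every coordinate that is changed is changed at least twice. This requires at least $m$ repetitions of coordinates. By permutation invariance, $\hat c^{\,2m}(0,0)\le C_mn^{-m}$. Hence
$$\|\mathbf 1_F\hat c\,\mathbf 1_F\|^{2m}\le C_mn^{C_3-m},$$
which tends to zero for $m>C_3$. So $\mathcal E(f)\ge\frac12\|f\|^2$.

Lemma 2.4 yields (3.2). Theorem 3.1 and Lemma 2.2(b) complete the proof. ∎

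**Remark 4.5.** We have $\sum_y|\mathfrak V(0,y)|^s<\infty$ for $s>1/(1+\alpha)$. By the theorem of Aizenman and Molchanov [2], the operator of Theorem 4.4 therefore has pure point spectrum when $n$ is fixed and $\lambda$ is large. So in high dimension the scalar $p$-adic Schrödinger operator undergoes an Anderson transition as $\lambda$ varies.
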